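\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\so}{\mathcal O}

\begin{document}
\title{Quantum flips: failure of functoriality along the minimal model program}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the functoriality of quantum cohomology under sequences of flips with
singular intermediate terms. We construct smooth projective rational varieties
$X$ and $X'$, with $X'$ obtained from $X$ by finitely many terminal flips, such
that the total Betti number of $X'$ exceeds that of $X$ by any prescribed
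factor. Hence no extension of quantum cohomology, Chow motives or derived
categories to terminal singularities can turn every flip into an embedding.
We also give, in every dimension at least seven, an explicit run of the minimal
model program between smooth varieties which admits no derived embedding.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

The minimal model program (MMP) simplifies a variety by divisorial
contractions and flips. Each step lowers the canonical class, and it has long
been expected that each step also splits off a part of the quantum cohomology
and of the derived category. We show that this expectation is false.

We work over $\C$. A \emph{flip} always means the flip of a small $K$-negative
extremal contraction of a projective $\Q$-factorial terminal variety, with no
boundary.

\subsection{Functoriality under flips}

For the local model of a simple flip $X\dashrightarrow X'$, Lee, Lin and Wang
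\cite{LLW} deformed the embedding of Chow motives found in \cite{LLW1} to an
embedding of $F$-manifolds
\begin{equation}\label{e:emb}
QH(X')\hookrightarrow QH(X).
\end{equation}
Decompositions of this kind are known for toric stacks \cite{GW,I1}, for
blow-ups \cite{I2}, and for simple GIT wall-crossings \cite{GYY}. Iritani
\cite{I1} conjectured that $QH(X')$ is a summand of $QH(X)$ whenever
$K_X\ge K_{X'}$ on a common resolution.

The MMP does not stay among smooth varieties, so a theory of functoriality has
to allow terminal singularities. On the categorical side this was made explicit
by Kawamata \cite{K1}, following Bondal and Orlov \cite{BO}: one should attach
a category to each variety occurring in the MMP, in such a way that each step
gives a semiorthogonal decomposition. He carried this out for toric varieties
\cite{K2}.

Recently N.~Zhang and S.~Zhang \cite{ZZ} found smooth varieties with
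$K_X\ge K_{X'}$ and no embedding $D^b(X')\hookrightarrow D^b(X)$. Their maps
involve an inverse flip or an elementary transformation. An inequality of
canonical classes is weaker than a run of the MMP, so the question for flips
remained open.

\subsection{Statement of results}

Whatever is attached to the singular varieties, embeddings can be composed. It
is therefore enough to look at sequences of flips with smooth ends.

\begin{theorem}\label{t:main}
For every $c>0$ there are smooth projective rational varieties $X$, $X'$ and a
finite sequence of flips $X\dashrightarrow\cdots\dashrightarrow X'$ such that
\[
\dim H^{\rm even}(X')>c\cdot\dim H^*(X).
\]
The same statement holds with $H^{\rm odd}(X')$ in place of $H^{\rm even}(X')$.
\end{theorem}

\begin{corollary}\label{c:main}
There is a sequence of flips $X\dashrightarrow X'$ with smooth projective ends
such that
\begin{itemize}
\item[(1)] there is no embedding \eqref{e:emb}, for the full or the even
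quantum cohomology, after any analytic continuation or extension of scalars;
\item[(2)] the Chow motive of $X'$ is not a summand of that of $X$;
\item[(3)] there is no fully faithful exact $\C$-linear functor
$D^b(X')\to D^b(X)$.
\end{itemize}
In particular, none of these three invariants can be extended to projective
$\Q$-factorial terminal varieties so that every flip induces an embedding.
\end{corollary}

Thus Iritani's conjecture fails already at the formal level, even for
compositions of flips, and Kawamata's expectation fails for every choice of
categories.

The varieties in Theorem \ref{t:main} have very large dimension. A finer
obstruction appears much earlier. Put $\alpha^\vee=(\sqrt{-1})^k\alpha$ for
$\alpha\in H^k(X)$, and let
\[
\chi_X(\alpha,\beta)=\int_X\alpha^\vee\beta\,{\rm Td}(X)
\]
be the Euler pairing.

\begin{theorem}\label{t:seven}
For every $n\ge7$ there is a sequence of flips and $K$-negative extremal
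divisorial contractions $X\dashrightarrow X'$ between smooth projective
$n$-folds with the following property. No linear map
$H^*(X',\R)\to H^*(X,\R)$ preserves both the Euler pairing and the Hodge degree
$p-q$. In particular $D^b(X')$ does not embed in $D^b(X)$.
\end{theorem}

For odd $n$ these examples have only even cohomology. The
$\widehat\Gamma$-integral structure identifies the real flat sections of the
Dubrovin connection, and their pairing, with $H^*(X,\R)$ and $\chi_X$. So Theorem
\ref{t:seven} also excludes a sectorial decomposition of quantum $D$-modules of
the type considered in \cite{I1}, if it is to respect the Hodge degree.

We sketch the proof of Theorem \ref{t:main}. We attach multiplicities to the
rays of a fan, which is then a model for a toric variety fibred over $P^1$. In
\S\ref{s:flips} we turn an inequality between the canonical classes of two such
models into an actual sequence of flips. To do this we pull the fibration back
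along a pencil of hypersurfaces in a product of projective spaces. The factors
of this product provide the new vertices needed to pass from one fan to the
other. In \S\ref{s:coh} we show that the Betti numbers of the two ends are
governed by the difference between the Euler numbers of the special and the
general fibre. In \S\ref{s:fans} we give two fans in $\R^4$ for which the
canonical class drops while this difference grows. Theorem \ref{t:seven} is
proved in \S\ref{s:seven}.

The tools are the secondary fan \cite{CLS} and Mori dream spaces \cite{HK}.
Repeating a homogeneous coordinate is the construction of \cite{BBCG}, and the
new vertices play a role similar to that of the colours in the horospherical
MMP \cite{Pa}. Our results say nothing against functoriality for a single flip
between smooth varieties. The sequence in Theorem \ref{t:main} consists of two
partial runs of the MMP with scaling, which meet at a singular variety. We do
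not know whether one run would suffice.

\section{From marked fans to flips}\label{s:flips}

The combinatorial input is described in \S\ref{ss:marked}. We then construct
three chambers (\S\ref{ss:chambers}), a Cox ring (\S\ref{ss:cox}), and the flips
(\S\ref{ss:flips}).

\subsection{Marked fans}\label{ss:marked}

Let $\Lambda$ be a lattice of rank at least two with a surjection
$h:\Lambda\to\Z$, called the height. Put $h_\pm=\max(\pm h,0)$. All fans are
complete, and \emph{generator} means primitive generator of a ray.

A \emph{marked fan} is a smooth projective fan $\Sigma$ in $\Lambda_\R$, with an
integer $m(v)$ for each generator $v$, such that
\begin{itemize}
\item[(a)] no cone meets both $\{h>0\}$ and $\{h<0\}$;
\item[(b)] the generators outside $\{h=0\}$ are $q_1,\dots,q_s$ of height $1$
and one generator $q_\infty$ of height $-1$;
\item[(c)] $m=1$ on $Q:=\{q_1,\dots,q_s,q_\infty\}$, and $m\ge2$ elsewhere.
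\end{itemize}
Let $\varphi_\Sigma$ be the function which is linear on each cone and satisfies
$\varphi_\Sigma(v)=m(v)$. The \emph{defect} of $\Sigma$ is
\begin{equation}\label{e:defect}
\delta(\Sigma)=\sum_\tau\prod_{v\in\tau}\frac1{m(v)},
\end{equation}
where $\tau$ runs over the maximal cones containing at least two of
$q_1,\dots,q_s$, and $v$ over the generators of $\tau$.

\begin{definition}
A pair of marked fans $(\Sigma_1,\Sigma_2)$ with the same set $Q$ is
\emph{admissible} if it has a projective simplicial common refinement $\Sigma_0$
such that $\varphi_{\Sigma_1}<\varphi_{\Sigma_2}$ at all generators of
$\Sigma_0$ outside $Q$.
\end{definition}

We write $\varphi_j=\varphi_{\Sigma_j}$. The aim of \S\ref{s:flips} and
\S\ref{s:coh} is the following result.

\begin{theorem}\label{t:real}
Let $(\Sigma_1,\Sigma_2)$ be admissible. For each $N\ge3$ there are smooth
projective rational varieties $X_1$, $X_2$, a sequence of flips
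$X_1\dashrightarrow X_2$, and a number $\mu_N$, positive for large $N$, such
that
\[
\dim H^*(X_j)=\mu_N\big(\delta(\Sigma_j)+O(1/N)\big),\qquad j=1,2,
\]
as $N\to\infty$. Apart from a contribution $\mu_N\,O(1/N)$, this cohomology
lies in degrees of one parity, and that parity alternates with $N$.
\end{theorem}

\subsection{Three chambers}\label{ss:chambers}

We choose a family $(u_i,m_i)\in\Lambda\times\Z_{>0}$ indexed by a finite set
$I=I_e\sqcup I_a$.
\begin{itemize}
\item The set $I_e$ of \emph{end indices} is the disjoint union of $Q$, the
other generators of $\Sigma_1$, and the other generators of $\Sigma_2$. Here
$(u_i,m_i)=(v,m(v))$.
\item The set $I_a$ of \emph{auxiliary indices} has one element $i$ for each
generator of $\Sigma_0$ outside $Q$. We take for $u_i$ a large multiple of that
generator, and choose an integer $m_i\ge3$ with
\begin{equation}\label{e:between}
\varphi_1(u_i)<m_i<\varphi_2(u_i).
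\end{equation}
It has one further element $*$, with $h(u_*)=-3$ and $m_*=N+1$.
\end{itemize}
Only $m_*$ depends on $N$. Let $I(\Sigma_j)\subset I$ be the set of indices
belonging to the rays of $\Sigma_j$, for $j=0,1,2$. Any two of these three sets
meet in $Q$.

Let $A$ be the cokernel of $\Lambda^\vee\to\Z^I$,
$\lambda\mapsto(\lambda(u_i))_i$. It is free because $\Sigma_1$ is smooth. Denote
by $D_i\in A$ the images of the basis vectors. For
$\Sigma\in\{\Sigma_0,\Sigma_1,\Sigma_2\}$, let $C(\Sigma)\subset A_\R$ be the open
cone of classes $\sum c_iD_i$ for which there is a strictly convex piecewise
linear function $\psi$ on $\Sigma$ with
\[
c_i=\psi(u_i)\ \text{ for } i\in I(\Sigma),\qquad
c_i>\psi(u_i)\ \text{ for } i\notin I(\Sigma).
\]

\begin{lemma}\label{l:move}
Let $(\Sigma,\Sigma')$ be $(\Sigma_1,\Sigma_0)$ or $(\Sigma_0,\Sigma_2)$. There is
$\theta\in C(\Sigma)$ with $\theta-\sum m_iD_i\in C(\Sigma')$.
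\end{lemma}

\begin{proof}
It suffices to find strictly convex functions $\psi$ on $\Sigma$ and $\psi'$ on
$\Sigma'$ such that
\begin{equation}\label{e:signs}
\psi(u_i)-m_i-\psi'(u_i)\quad
\begin{cases}=0,& i\in Q,\\ >0,& i\in I(\Sigma)\setminus Q,\\
<0,& i\in I(\Sigma')\setminus Q.\end{cases}
\end{equation}
Indeed, we may then put $c_i=\psi(u_i)$ on $I(\Sigma)$, put
$c_i=\psi'(u_i)+m_i$ on $I(\Sigma')$, and take the other $c_i$ large.

Let $\beta$ be strictly convex on $\Sigma_0$. For $j=1,2$ let $\alpha_j$ be
strictly convex on $\Sigma_j$. Let $\beta_j$ be linear on the cones of
$\Sigma_j$, equal to $\beta$ on $Q$ and to $\beta+1$ at the other generators.
Take $T\gg0$ and $0<\epsilon\ll1$. In the first case put
\[
\psi=T\alpha_1+\varphi_1+\epsilon\beta_1,\qquad \psi'=T\alpha_1+\epsilon\beta .
\]
The three expressions in \eqref{e:signs} are $0$, $\epsilon$ and
$\varphi_1(u_i)-m_i+O(\epsilon)$. In the second case put
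\[
\psi=T\alpha_2+\epsilon\beta,\qquad \psi'=T\alpha_2-\varphi_2+\epsilon\beta_2 .
\]
They are now $0$, $\varphi_2(u_i)-m_i+O(\epsilon)$ and $-\epsilon$. In both cases
the functions are strictly convex on the required fans, and
\eqref{e:between} gives the signs.
\end{proof}

\subsection{The Cox ring}\label{ss:cox}

Put $d_i=1$ for $i\in I_a\setminus\{*\}$ and $d_i=0$ otherwise, and let
$b_i=m_i+d_i$. The torus $G={\rm Hom}(A,\C^\times)$ acts on
\[
U=\bigoplus_{i\in I}\C^{b_i},
\]
and the coordinates in the $i$-th block have degree $D_i$. The blocks indexed
by $Q$ are single variables $x_1,\dots,x_s,x_\infty$. Put $x_+=x_1\cdots x_s$.

For each of the three fans $\Sigma$, let $U^\Sigma\subset U$ be the set of points
whose vanishing blocks form a subset of $I(\Sigma)$ spanning a cone of $\Sigma$.
This is the semistable locus for every rational $\theta\in C(\Sigma)$. Indeed,
$\theta=\sum c_iD_i$ is a non-negative combination of $\{D_i\}_{i\notin J}$ if and
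only if some linear form $\lambda$ satisfies $\lambda(u_i)\le c_i$ for all $i$,
with equality on $J$. The geometric quotient $P_\Sigma=U^\Sigma/G$ is a
projective toric variety. For $\Sigma_1$ and $\Sigma_2$ the action is free and
$P_\Sigma$ is smooth. By (a), $x_+$ and $x_\infty$ have no common zero on
$U^\Sigma$.

Consider
\[
B_0=\prod_{i\in I_a\setminus\{*\}}P^{b_i-1},\qquad B=B_0\times P^N,\qquad
k=\dim B_0\ge3 .
\]
Let $g_\pm$ be general forms on $B$ of multidegree
$(d_i+h_\pm(u_i))_{i\in I_a}$. Thus $g_+$ comes from an ample divisor
$Z_+\subset B_0$, while $g_-$ defines an ample divisor $Z\subset B$ of degree $3$
along $P^N$. The varieties $Z_+$, $Z$ and $Z'=Z\cap(Z_+\times P^N)$ are smooth
and connected. Introduce one more variable $e$, and set
\[
R=\C[U][e]\big/(e\,x_+-g_-,\ e\,x_\infty-g_+),\qquad Y={\rm Spec}\,R .
\]
The relation $\sum h(u_i)D_i=0$ says that
$\deg g_--\deg x_+=\deg g_+-\deg x_\infty$. We give $e$ this degree, so that $R$
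is $A$-graded. Let $Y^\Sigma$ be the preimage of $U^\Sigma$ in $Y$.

\begin{lemma}\label{l:ufd}
The ring $R$ is a factorial complete intersection with only constant units.
For each of the three fans, $Y\setminus Y^\Sigma$ has codimension at least two.
\end{lemma}

\begin{proof}
The two equations are distinct irreducible polynomials, so $R$ is a complete
intersection. So is $R/(e)=\C[U]/(g_+,g_-)$. The locus where an auxiliary block
vanishes has codimension at least $4$ in $U$. Away from it, ${\rm Spec}\,R/(e)$
is smooth over $Z'$ with connected fibres. Hence $R/(e)$ is a domain. Its
dimension is $\dim R-1$, so $e$ is not a zero divisor.

In $R[1/e]$ the second equation eliminates $x_\infty$, and what remains is a
domain. The elements $x_2,\dots,x_s$ are prime in it, since $g_-$ is
irreducible. Inverting them eliminates $x_1$ and leaves a localized polynomial
ring. Nagata's criterion now shows that $R$ is factorial. One can give positive
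weights to all variables so that both equations are homogeneous. Hence the
units are constant.

At a point of $Y\setminus Y^\Sigma$, either a block outside $Q$ vanishes, or two
of the variables indexed by $Q$ vanish. A block in $I_e\setminus Q$ consists of
at least two variables which do not occur in the equations. If an auxiliary
block vanishes, then $g_-=0$ and so $ex_+=0$; this has codimension at least $5$
in $U\times\C$. If $x_j=x_{j'}=0$ with $j\neq j'\le s$, then $g_-=0$ and
$ex_\infty=g_+$. If $x_j=x_\infty=0$, then $g_+=g_-=0$. These last two loci have
codimension $4$ in $U\times\C$. As $Y$ has codimension $2$, we are done.
\end{proof}

Since $x_+$ and $x_\infty$ have no common zero on $U^\Sigma$, the equations
determine $e$ there. Thus $X_\Sigma:=Y^\Sigma/G$ is the hypersurface
\begin{equation}\label{e:hyp}
x_+\,g_+=x_\infty\,g_-
\end{equation}
in $P_\Sigma$, and in particular it is projective. For rational
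$\theta\in C(\Sigma)$ it is also an open subset of the irreducible variety
${\rm Proj}\bigoplus_nR_{n\theta}$, where $n$ runs over the sufficiently
divisible integers. Hence it equals this variety. Write $X_j=X_{\Sigma_j}$. As
$g_\pm$ vary, the hypersurfaces \eqref{e:hyp} form a linear system without base
points. So $X_1$ and $X_2$ are smooth by Bertini's theorem.

\subsection{The flips}\label{ss:flips}

\begin{proposition}\label{p:flips}
The birational maps $X_1\dashrightarrow X_0$ and $X_0\dashrightarrow X_2$ are
compositions of flips.
\end{proposition}

\begin{proof}
The map $Y^{\Sigma_1}\to X_1$ is a $G$-torsor. By Lemma \ref{l:ufd},
${\rm Pic}\,X_1=A$ and $R$ is the Cox ring of $X_1$. So $X_1$ is a Mori dream space
\cite[Proposition 2.9]{HK}. By the same lemma, $X_0$ and $X_2$ are isomorphic to
$X_1$ in codimension one. The open cone $C(\Sigma_j)$ consists of ample classes on
$X_j$, which also shows that $X_0$ is $\Q$-factorial.

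For a complete intersection Cox ring, the canonical class is the sum of the
degrees of the equations minus the sum of the degrees of the variables
\cite[Proposition 3.3.3.2]{ADHL}. This gives
\[
K=-\sum b_iD_i+\deg x_\infty+\deg g_-=-\sum m_iD_i+\sum h_-(u_i)D_i .
\]
The function $h_-$ is convex, and it is linear on the cones of all three fans.
So adding the last sum maps each $C(\Sigma_j)$ into itself. By Lemma
\ref{l:move}, for each of the two maps there is a class $\theta$ which is ample on
the source and such that $\theta+K$ is ample on the target. These are open
conditions, so we may take $\theta$ general.

By \cite[Proposition 1.11]{HK}, the movable cone is the union of the polyhedral
nef cones of finitely many small $\Q$-factorial modifications. Two such cones
with a common facet are related by the two small extremal contractions defined
by that facet. The segment $\theta+tK$, $0\le t\le1$, lies in the interior of the
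movable cone and meets no face of codimension two. When it leaves a nef cone, $K$
is negative on the contracted ray. When it enters the next one, $K$ is positive
on the contracted ray. Thus each crossing is a flip. All the varieties are
terminal, since $X_1$ is smooth and flips preserve terminal singularities
\cite[Corollary 3.42]{KM}.
\end{proof}

\section{Cohomology of the smooth models}\label{s:coh}

In this section $\Sigma$ is $\Sigma_1$ or $\Sigma_2$. We first stratify
$X_\Sigma$ over $B$, and then let $N$ tend to infinity.

\subsection{The fibration over $B$}

The auxiliary blocks do not vanish on $U^\Sigma$. So $P_\Sigma\to B$ is a Zariski
locally trivial bundle. Its fibre $V$ is the smooth projective toric variety
obtained as in \S\ref{ss:cox} from the index set $I_e$ alone, and it does not
depend on $N$. Put $V_0=\{x_+=0\}$ and $V_\infty=\{x_\infty=0\}$ in $V$.

\begin{lemma}\label{l:class}
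The variety $X_\Sigma$ is rational. In the Grothendieck ring of varieties,
\begin{equation}\label{e:class}
[X_\Sigma]=[B][V_\infty]+[Z]\big([V_0]-[V_\infty]\big)+[Z']\big([V]-[V_0]\big).
\end{equation}
Moreover $\chi(V_0)-\chi(V_\infty)=\Pi\,\delta(\Sigma)$, where
$\Pi=\prod_{i\in I_e}m_i$.
\end{lemma}

\begin{proof}
Over $Z'$ the fibre of \eqref{e:hyp} is $V$, and over $Z\setminus Z'$ it is $V_0$.
Over $B\setminus Z$ the equation forces $x_+\ne0$ and determines $x_\infty$. By (a)
and (b), every cone in $\{h=0\}$ spans a cone together with $q_\infty$. So setting
$x_\infty=0$ identifies this part of $X_\Sigma$ with the bundle with fibre
$V_\infty$. This proves rationality and \eqref{e:class}.

A torus fixed point of $V$ consists of a maximal cone $\tau$ and a choice of one
coordinate in each block of $I_e$ not belonging to $\tau$. Thus $\tau$ accounts
for $\Pi\prod_{v\in\tau}m(v)^{-1}$ fixed points. They lie in $V_0$ if
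$\tau\subset\{h\ge0\}$, and in $V_\infty$ otherwise. Each cone of codimension one
in $\{h=0\}$ is a facet of one maximal cone on each side, and these two
contribute equally. The maximal cones not arising in this way are exactly those
in \eqref{e:defect}.
\end{proof}

\subsection{Asymptotics of Betti numbers}

\begin{lemma}\label{l:asym}
Let $S$ be a smooth projective variety of dimension $r$, with an ample class $a$.
Let $\eta$ be the hyperplane class of $P^N$, and let $Z_S\subset S\times P^N$ be a
smooth divisor of class $a+3\eta$. As $N\to\infty$, the middle Betti number of
$Z_S$ is asymptotic to a positive constant times $2^NN^r$. The sum of the other
Betti numbers is $O(N)$.
\end{lemma}

\begin{proof}
The second claim follows from the Lefschetz hyperplane theorem and Poincar\'e
duality. It remains to estimate $|\chi(Z_S)|$. Write $[\eta^N]$ for the
coefficient of $\eta^N$. Adjunction gives
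\[
\chi(Z_S)=(N+1)\chi(S)-\sum_{j=0}^r(-1)^j\Big(\int_Sc_{r-j}(S)\,a^j\Big)\,
[\eta^N]\frac{(1+\eta)^{N+1}}{(1+3\eta)^{j+1}} .
\]
Viewing the coefficient as a residue and substituting $w=\eta/(1+\eta)$, it
becomes
\[
[w^N]\frac{(1-w)^{j-1}}{(1+2w)^{j+1}}\ \sim\
(-2)^N\Big(\frac32\Big)^{j-1}\frac{N^j}{j!} .
\]
The term $j=r$ dominates, because $\int_Sa^r>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:real}]
The flips are given by Proposition \ref{p:flips}. Apply the virtual Poincar\'e
polynomial to \eqref{e:class}. The varieties $V$, $V_0$, $V_\infty$ are unions of
torus orbits, so their polynomials are even. Let $b^\varepsilon$ denote the sum of
the Betti numbers in degrees of parity $\varepsilon$. We obtain
\[
b^\varepsilon(X_\Sigma)=b^\varepsilon(B)\chi(V_\infty)
+b^\varepsilon(Z)\,\Pi\,\delta(\Sigma)
+b^\varepsilon(Z')\big(\chi(V)-\chi(V_0)\big).
\]
By Lemma \ref{l:asym} with $S=B_0$, the middle Betti number $b_{k+N-1}(Z)$ has
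exact order $2^NN^k$, and the rest of $H^*(Z)$ has dimension $O(N)$. With $S=Z_+$
we get $\dim H^*(Z')=O(2^NN^{k-1})$. Also $\dim H^*(B)=O(N)$. So the theorem
holds with $\mu_N=\Pi\,b_{k+N-1}(Z)$, the dominant parity being that of $k+N-1$.
\end{proof}

\section{An admissible pair with growing defect}\label{s:fans}

\begin{proposition}\label{p:pair}
For every $\ell\ge2$ there is an admissible pair in $\Z^4$ with
\[
\delta(\Sigma_1)\le2,\qquad \delta(\Sigma_2)\ge\ell/9 .
\]
\end{proposition}

In $\Sigma_2$ there will be a long strip of cones with small marks, all of which
count towards the defect. In $\Sigma_1$ this strip will be covered by cones with
smaller marks, only three of which count.

\subsection{Cutting a fan}

Let $W$ be a smooth projective fan satisfying (a). Assume that its generators
have heights $0,\pm1$ and that at most two have height $1$. Let $f$ be an integral
function which is linear on the cones of $W$. Add a new first coordinate $x$, with
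basis vector $e_x$. Cut each cone $\R\times\tau$, $\tau\in W$, along the two
graphs
\[
x=f,\qquad x=f+h_+ .
\]
The resulting fan is projective: if $\psi$ is strictly convex on $W$, then
$|x-f|+|x-f-h_+|+T\psi$ is strictly convex on it for $T\gg0$. Its generators are
$\pm e_x$, the lifts $(f(v),v)$ of the generators of $W$, and second lifts
$(f(q)+1,q)$ of those of height $1$.

The \emph{outer} cones, which contain $\pm e_x$, are smooth. The \emph{middle}
cone over $\tau$, between the two graphs, is smooth if $\tau$ has one generator of
height $1$. If $\tau$ has two, the middle cone is the join of a smooth cone with
the cone over a unit square. A star subdivision at a vertex of the square cuts it
into two smooth cones. We denote by $W[f]$ the smooth projective fan so obtained.

\subsection{The two fans}

Start from the fan of $P^1\times P^1$ in the $(w,h)$-plane. For $t\in\Z$, cut it
with $f=t\max(w,0)$, calling the new coordinate $y$. This gives a fan $W(t)$ in
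$(y,w,h)$-space. Its generators of height $1$ are $p_0=(0,0,1)$ and $p_1=(1,0,1)$.
Put $r_j=(j,1,0)$.
\begin{itemize}
\item Let $W_1$ be obtained from $W(0)$ by star subdivisions at
$r_1,\dots,r_\ell$, in this order. These generators are joined to $p_1$ and not to
$p_0$. The cone $\langle r_0,p_0,p_1\rangle$ remains.
\item Let $W_2$ be obtained from $W(\ell+1)$ by star subdivisions at
$r_\ell,\dots,r_0$, in this order. These generators are joined to $p_0$ and not to
$p_1$.
\end{itemize}
Each step is the blow-up of a two-dimensional cone, so both fans are smooth and
projective.

We now cut again, passing to coordinates $(x,y,w,h)$. In both cases $Q$ will
consist of
\[
q_{ab}=(a,b,0,1)\quad(a,b\in\{0,1\}),\qquad q_\infty=(0,0,0,-1),
\]
and the square is subdivided at $q_{00}$. Write $[x,y]$ for the point $(x,y,1,0)$.

\emph{The fan $\Sigma_2$} is $W_2[0]$. The generators $[0,j]$, $0\le j\le\ell$, are
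called \emph{light} and are marked $3$. Its other generators of height $0$ are
called \emph{heavy} and are marked $M_2$.

\emph{The fan $\Sigma_1$} is obtained from $W_1[f]$, where $f(r_j)=\ell$ for
$1\le j\le\ell$ and $f=0$ at all other generators. For $a=\ell-1,\dots,0$ in turn,
and for each $a$ for $j=1,\dots,\ell$, perform the star subdivision at
\[
[a,j]=[a+1,j]-e_x .
\]
These are again blow-ups of two-dimensional cones. The new generators, together
with $[0,0]$ and $[\ell,1]$, are called light and are marked $2$. The other
generators of height $0$ are called heavy and are marked $M_1$.

In the plane $\{w=1,h=0\}$, the part of $\{0\le y\le\ell\}$ to the left of the
graph of $f$ consists of $\ell$ half-strips. Each star subdivision cuts a
triangle off each adjacent half-strip. It follows that the polygon
\[
\Omega={\rm conv}\{[0,0],[0,1],[\ell,1]\}\ \cup\
\{[x,y]: 0\le x\le\ell-1,\ 1\le y\le\ell\}
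\]
is tiled by triangles of $\Sigma_1$ with light vertices. Each of these triangles
spans a cone of $\Sigma_1$ with $q_{01}$, and another with $q_\infty$.

\begin{lemma}\label{l:defects}
We have $\delta(\Sigma_2)\ge\ell/9$, and $\delta(\Sigma_1)\to5/4$ as
$M_1\to\infty$.
\end{lemma}

\begin{proof}
The $\ell$ middle cones $\langle[0,j],[0,j+1],q_{00},q_{10}\rangle$, $0\le j<\ell$,
of $\Sigma_2$ contribute $1/9$ each.

The subdivisions at $[a,j]$ only affect cones with at most one generator of height
$1$. So $\delta(\Sigma_1)$ can be computed in $W_1[f]$, where the only light
generators are $[0,0]$ and $[\ell,1]$. The maximal cones there with no heavy
generator are the two joins of $[0,0]$ with half of the square, and
$\langle[0,0],[\ell,1],q_{01},q_{11}\rangle$. They contribute $1/2+1/2+1/4$. The
other contributions tend to zero.
\end{proof}

\subsection{Admissibility}

\begin{lemma}\label{l:cover}
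On the cone $S=\{0\le y\le\ell w,\ 0\le x\le h_+\}$ we have
\[
\varphi_1=|h|+2w,\qquad\varphi_2=|h|+3w .
\]
\end{lemma}

\begin{proof}
It suffices to show that, in each fan, $S$ is covered by cones without heavy
generators. For $\Sigma_2$, it is the union of the cones
$\langle[0,j],[0,j+1],q_{00},q_{10}\rangle$ and
$\langle[0,j],[0,j+1],q_\infty\rangle$, $0\le j<\ell$.

For $\Sigma_1$, by homogeneity and continuity we may consider a point
$z=(x,y,1,h)\in S$. If $h\le0$, then $z=[0,y]+|h|q_\infty$ with $[0,y]\in\Omega$. If
$h>0$ and $y\le h$, then $z$ lies in the cone spanned by $[0,0]$ and the square.

Now let $0<h<y$ and put $y'=y-h$. Then $z=[x,y']+h\,q_{01}$. If $y'\ge1$, then
$x\le h\le\ell-1$, so $[x,y']\in\Omega$. If $y'<1$ and $x\le\ell y'$, again
$[x,y']\in\Omega$. If $y'<1$ and $t:=x-\ell y'>0$, then $t\le h$ and
\[
z=(1-y')[0,0]+y'[\ell,1]+(h-t)\,q_{01}+t\,q_{11}
\]
lies in the last cone listed in the proof of Lemma \ref{l:defects}.
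\end{proof}

\begin{proof}[Proof of Proposition \ref{p:pair}]
Fix $M_1\ge2$ so that $\delta(\Sigma_1)\le2$. The intersections of cones of
$\Sigma_1$ and $\Sigma_2$ form a projective fan. Star subdivisions at all its rays
make it simplicial without adding rays. Call the result $\Sigma_0$. It does not
depend on $M_2$.

Let $v\notin Q$ be a generator of $\Sigma_0$, and let $\tau$ be the smallest cone of
$\Sigma_2$ containing $v$. The cones spanned by elements of $Q$ are the same in
$\Sigma_1$ and $\Sigma_2$, so they contain no new rays. Hence $\tau$ has a light or a
heavy generator. If it has a heavy one, then $\varphi_2(v)\to\infty$ as
$M_2\to\infty$, while $\varphi_1(v)$ stays fixed. Otherwise $\tau\subset S$, because
the light generators of $\Sigma_2$ are joined in $Q$ only to $q_{00}$, $q_{10}$ and
$q_\infty$. Then $w(v)>0$, and Lemma \ref{l:cover} gives $\varphi_1(v)<\varphi_2(v)$.
So the pair is admissible for large $M_2$.
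\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Take $\ell\ge2$ with $\ell>18c$. Apply Theorem \ref{t:real} to the pair of
Proposition \ref{p:pair}, with $N$ large and of the appropriate parity. Put
$X=X_1$ and $X'=X_2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
Take $c=1$ and the even case of Theorem \ref{t:main}. The dimension of the
$F$-manifold $QH$ is that of the cohomology, which gives (1). Taking Betti
realizations gives (2). By Orlov's theorem \cite[Theorem 5.14]{Huy}, a fully
faithful functor is a Fourier--Mukai transform, and its composite with its right
adjoint has the structure sheaf of the diagonal as kernel. So it is injective on
cohomology, which gives (3). An extension as in the last statement would yield
the excluded embeddings by composition.
\end{proof}

\section{An example in dimension seven}\label{s:seven}

We prove Theorem \ref{t:seven}. Put $d=n-4\ge3$, and let
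$F=\{g=0\}\subset P^{d+2}$ be a smooth hypersurface of degree $d$. It is a Fano
variety of index $3$; for $n=7$ it is a cubic fourfold. The two ends will be
bundles of toric threefolds over $F$. As in \cite[\S4]{ZZ}, the threefolds are
$P^1$-bundles related by a blow-down and elementary transformations, and the
obstruction comes from the Euler pairing. We use its signature.

\subsection{The run of the MMP}

Let $S_2=P^1\times P^1$. Let $S_1\to S_2$ be the toric blow-up which adds the
generators $(1,j)$, $j=1,\dots,4$, with divisors $E_j$. Then $E_3^2=-2$, $E_4^2=-1$
and $E_3\cdot E_4=1$. Let $L_2$ be an invariant divisor of bidegree $(2,3)$ which
avoids the blown-up point, and put $L_1=L_2+E_3-2E_4$ on $S_1$. Then
\begin{equation}\label{e:squares}
L_1^2=2<4=K_{S_1}^2,\qquad L_2^2=12>8=K_{S_2}^2 .
\end{equation}
Let $V_j=P(\so\oplus\so(L_j))$ over $S_j$, with fan $\Sigma_j$ in $\Z^3$. The two
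fans agree outside the part lying over the first quadrant. Over that quadrant,
the generators of $\Sigma_2$ are $\pm e_3$, $(1,0,0)$ and $(0,1,0)$. Those of
$\Sigma_1$ are these together with
\[
(1,1,0),\quad(1,2,0),\quad(1,3,1),\quad(1,4,-2).
\]

Put $u=(1,3,0)$. For a maximal cone $\tau$ over the quadrant, let $\kappa(\tau)$ be
the sum of the coordinates of $u$ in the basis of generators of $\tau$. In
$\Sigma_2$ we have $\kappa=4$. In $\Sigma_1$ the relevant expressions are
\begin{align*}
u&=-2(1,0,0)+3(1,1,0)=-(1,1,0)+2(1,2,0)\\
&=(1,3,1)-e_3=(1,4,-2)-(0,1,0)+2e_3,
\end{align*}
and they give $\kappa\in\{1,2,0,-2\}$. Therefore
\begin{equation}\label{e:kappa}
\kappa<3\ \text{ on }\Sigma_1,\qquad\kappa>3\ \text{ on }\Sigma_2 .
\end{equation}

Use the notation of \S\ref{s:flips}, with one variable for each generator $v$ of
$\Sigma_1$ and a block $\C^{d+3}$ for $u$, on which we impose $g=0$. The
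resulting ring is factorial, since the cone over $F$ is. The quotient for the
chamber $C(\Sigma_j)$ is a smooth $V_j$-bundle $X_j$ over $F$. As before, the ring
is the Cox ring of $X_1$, and
\[
K=-\sum_vD_v-3D_u .
\]

\begin{lemma}
The map $X_1\dashrightarrow X_2$ is a composition of flips and $K$-negative
extremal divisorial contractions.
\end{lemma}

\begin{proof}
Take a general strictly convex function $\psi$ on $\Sigma_j$, and add to it a large
multiple of the pull-back of a strictly convex function on the fan of $S_2$. Let
$\psi_\tau$ be its linear extension from a maximal cone $\tau$. The values
$\psi_\tau(u)$ for cones over the quadrant are then larger than all the others.

Start from a class $\sum c_iD_i\in C(\Sigma_j)$ defined by $\psi$, and decrease
$c_u$. When $j=2$, take the coefficients of the four unused generators large.
The cones with $\psi_\tau(u)>c_u$ are removed, and $u$ is joined to the boundary of
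their union. Stop when exactly the cones over the quadrant have been removed.
For both $j$ we arrive in the same chamber, in which $u$ is joined to the four
cones spanned by $\pm e_3$ and one of $(1,0,0)$, $(0,1,0)$.

Follow the first path forwards, move inside this chamber, and follow the second
path backwards. The walls met are the hyperplanes
$\lambda_\tau:=c_u-\psi_\tau(u)=0$, and distinct ones are met at distinct times.
We have $\lambda_\tau(K)=\kappa(\tau)-3$. By \eqref{e:kappa}, each wall is crossed
in the direction of $K$.

Our chambers refine the Mori chambers of $X_1$ \cite[Theorem 2.3]{HK}. Along the
path no generator $v$ reappears, and the block of $u$ never defines a divisor. So
each crossing which changes the model is a divisorial contraction or a small
modification of one extremal ray \cite[Proposition 1.11]{HK}. The direction of
crossing shows that $K$ is negative on this ray.
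\end{proof}

\subsection{The signature of the Euler pairing}

Let $\nu(V)$ be the negative index of the quadratic form $\chi_V(a,a)$ on
$H^*(V,\R)$.

\begin{lemma}\label{l:nu}
We have $\nu(V_1)=2$ and $\nu(V_2)=3$.
\end{lemma}

\begin{proof}
Let $V=P(\so\oplus\so(L))$ over $S$ be either threefold. Write
${\rm Td}=e^{c_1/2}\widehat A$ and $a\sqrt{\widehat A}=v_0+v_1+v_2+v_3$, with
$v_i\in H^{2i}$. Then
\[
\chi_V(a,a)=v_0\Big(c_1v_2+\frac{v_0c_1^3}{48}\Big)-\frac12\,c_1v_1^2 .
\]
The first term contributes one hyperbolic plane. Put $\xi=-K_{V/S}/2$, so that
$\xi^2=L^2/4$ and $c_1=2\xi-K_S$. For $\gamma\in H^2(S,\R)$ and $t\in\R$,
\[
c_1\cdot(\gamma+t\xi)^2=2\Big(\gamma-\frac t2K_S\Big)^2+\frac{t^2}2\,(L^2-K_S^2).
\]
By the Hodge index theorem and \eqref{e:squares}, this form has positive index
$1$ for $V_1$ and $2$ for $V_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:seven}]
Take $X=X_1$ and $X'=X_2$. By the Leray--Hirsch theorem,
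\[
\mathcal H_j:=\bigoplus_{p-q=d-1}H^{p,q}(X_j)=H^{d,1}(F)\otimes H^*(V_j).
\]
By Griffiths' residue theorem, $H^{d,1}(F)$ is the degree $d-3$ part of the
Jacobian ring of $g$. So its dimension $\rho$ is positive. For
$\sigma,\sigma'\in H^{d,1}(F)$ the product $\bar\sigma\sigma'$ has top degree on $F$.
Hence
\[
\chi_{X_j}(\overline{\sigma a},\sigma'b)
=\Big(\int_F\bar\sigma^\vee\sigma'\Big)\,\chi_{V_j}(\bar a,b).
\]
By the Hodge--Riemann relations, the first factor is a constant $\zeta\neq0$ times
a positive definite Hermitian form. So the Hermitian form
${\rm Re}\,\big(\zeta^{-1}\chi_{X_j}(\bar\alpha,\alpha)\big)$ on $\mathcal H_j$ has
negative index $\rho\,\nu(V_j)$. A real map preserving $p-q$ and the Euler pairing
would send a negative definite subspace of $\mathcal H_2$ of dimension $3\rho$
isometrically into $\mathcal H_1$. This contradicts Lemma \ref{l:nu}.

Finally, let $\Phi:D^b(X')\to D^b(X)$ be fully faithful, with kernel $\mathcal P$.
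The map $\alpha\mapsto{\rm pr}_{X*}\big({\rm ch}(\mathcal P)\,\alpha\,{\rm Td}(X')\big)$
is real and preserves $p-q$. The right adjoint of $\Phi$ has kernel
$\mathcal P^\vee\otimes\omega_{X'}[n]$. Since ${\rm Td}^\vee=e^{-c_1}{\rm Td}$ and
$\dim X=\dim X'$, the corresponding map on cohomology is adjoint to the first for
the Euler pairings. It is also a left inverse. So the first map preserves the
Euler pairing, which we have shown to be impossible.
\end{proof}

\end{document}
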